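# ON NARROWEST STRIPS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Among any $n$ points of the unit square there are three in a strip of width about $2/n$. We prove that, for large $n$, there are three in a strip of width $n^{-1}\exp\{-(\log n)^{\gamma}\}$, where $\gamma>0$ is an absolute constant. The saving exceeds every power of $\log n$. This goes well beyond the bound $o(1/n)$ conjectured by Motzkin and Schmidt, and beyond the logarithmic saving once announced by Beck. The main step shows that a count of nearly collinear triples is stable as the tolerance shrinks, unless the points have local additive structure. Such structure is excluded by the Bogolyubov–Ruzsa lemma.

## 1. The problem

Place $n$ points in the unit square, and find the narrowest strip containing three of them. Let $\Phi(n)$ be the supremum of its width over all placements. Cutting the square into vertical strips gives $\Phi(n)\le(2+o(1))/n$. Motzkin and, independently, Schmidt conjectured that $\Phi(n)=o(1/n)$; see [5, Section 11.2] and [7, Conjecture 1].

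This is a companion of Heilbronn's problem, in which the area of a triangle replaces its width. For random points, Grimmett and Janson [10] showed that the smallest triangle has area of order $n^{-3}$ and diameter of order 1, so it is small because it is flat. For extremal placements the smallest area lies between $n^{-2+\eta}$, for some $\eta>0$ [12], and $n^{-7/6+o(1)}$ [8]. The upper bound does not transfer to $\Phi(n)$, since the triangle it provides may have short sides.

Much less has been published about widths. Beck [2] proved the conjecture for sets with one point in each square of a $\sqrt n\times\sqrt n$ grid. He later announced the general bound $O(n^{-1}(\log n)^{-1/10})$, but according to [3] his argument had a gap. Bhowmick and Gottwald [3] recently obtained
$$10^{-13}n^{-194/103}\le\Phi(n)\le\big(\tfrac34+o(1)\big)/n .$$
We shall prove that $\Phi(n)\le n^{-1}\exp\{-(\log n)^\gamma\}$.

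Two formulae of [10] indicate the approach. The second moment of the mass carried by a line is a mean reciprocal distance, and its third moment measures the frequency of nearly collinear triples. Sums of reciprocal distances, which go back in this subject to Schmidt [15], gain only logarithmic factors when used directly. We use them only to find triples that are collinear to a coarse tolerance, and then show that the normalized number of such triples hardly changes as the tolerance is reduced.

This stability theorem is proved in Section 3. We linearize the collinearity condition on small cells and take Fourier transforms, a device familiar from the smoothing inequalities of Bourgain [4] and Christ [6]. Large Fourier coefficients in many directions force large additive energy, and a theorem of Sanders [14] then places too many points near a line.

Section 4 treats points on a rectifiable curve. Sections 5 and 6 reduce the general case to that one. The reduction uses the stability theorem again, together with Roth's comparison of two strip widths in $L^2$ (see [13], [7]).

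We have not optimized $\gamma$. We do not know whether a power of $n$ can be saved, and the argument does not treat strips containing four or more points.

## 2. Notation and results

A finite subset of $\mathbb R^2$ is called *free* if no closed strip of width 1 contains three of its points.

**Theorem 2.1.** *Let $\gamma=10^{-8}$.*

(a) *For all large $N$, a free subset of a square of side $N$ has at most $N\exp\{-(\log N)^\gamma\}$ points.*

(b) *For all large $n$, we have $\Phi(n)\le n^{-1}\exp\{-(\log n)^\gamma\}$.*

Part (b) follows from (a) on dilating by $N=n\exp\{(\log n)^\gamma\}$.

**Corollary 2.2.** *Let $d\ge2$ and let $n$ be large. Among any $n$ points of $[0,1]^d$, some $d+1$ lie between two parallel hyperplanes at distance at most $C_d\,n^{-1}\exp\{-(\log n)^\gamma\}$.*

We shall need a variant of freeness that is preserved by shears. Write $p=(x_p,y_p)$ and $\pi_s(p)=y_p-sx_p$. If $x_a\ne x_b$, let $\ell_{ab}$ be the affine function whose graph passes through $a$ and $b$, and let $s_{ab}$ be its slope. For $x_a<x_b<x_c$, put
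$$D(a,b,c)=y_b-\ell_{ac}(x_b)=(x_b-x_a)(s_{ab}-s_{ac}).$$
For every $s$,

$$(2.1)\qquad D(a,b,c)=\pi_s(b)-(1-\beta)\pi_s(a)-\beta\pi_s(c),\qquad \beta=\frac{x_b-x_a}{x_c-x_a}.$$

A finite set $X$ is *admissible* if its abscissae differ pairwise by at least 1 and $|D|>1$ for all its triples. Taking alternate points from left to right, we see that a free set has an admissible subset containing at least half its points.

If $X$ is admissible, (2.1) shows that no unit interval contains three values of $\pi_s$ on $X$. Hence, for every $s$ and every interval $I$ of length $|I|\ge1$,

$$(2.2)\qquad \#\{p\in X:\pi_s(p)\in I\}\le4|I|,\qquad \#\{p\in X:x_p\in I\}\le2|I|.$$

We call $|I|$ the *height* of the strip $\pi_s^{-1}(I)$.

**Theorem 2.3.** *For all large $N$, an admissible set lying on a curve of length at most $N$ has at most $N\exp\{-(\log N)^{1/10}\}$ points.*

A *dyadic* number is one of the form $2^j$ with $j\in\mathbb Z$. For dyadic $t$, a *$t$-cell* is a half-open square of the grid $t\mathbb Z^2$. We say that $X$ is *$Q$-full at scale $t$* if every $t$-cell meeting $X$ contains at least $t/Q$ of its points. This is automatic for $t\le Q$.

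The letter $C$ denotes an absolute constant, not always the same, and $f\lesssim g$ means $f\le Cg$. We write $e(z)=e^{2\pi iz}$ and
$$\phi_\delta(z)=\delta^{-1}\max\{0,1-|z|/\delta\}.$$
Note that $\phi_1(D)=0$ for every triple of an admissible set.

## 3. Generalities

For finite $Z\subset\mathbb Z^2$, let $E(Z)$ be the number of solutions in $Z$ of $z_1+z_2=z_3+z_4$. We use four published results, in which $K\ge2$.

(T1) *Balog–Szemerédi–Gowers* [1], [9], [16]. If $E(Z)\ge|Z|^3/K$, there is $Z'\subseteq Z$ with $|Z'|\ge K^{-C}|Z|$ and $|Z'+Z'|\le K^C|Z'|$.

(T2) *Plünnecke–Ruzsa* [16]. If $|Z+Z|\le K|Z|$, then $|3Z-2Z|\le K^5|Z|$.

(T3) *Sanders* [14, Theorem 1.1]. If $|Z+Z|\le K|Z|$, then $2Z-2Z$ contains a proper generalized arithmetic progression of dimension at most $C(\log K)^6$ and size at least $\exp\{-C(\log K)^7\}|Z|$.

(T4) *The large sieve* [11]. If the points $\theta_i\in\mathbb R^2/\mathbb Z^2$ are $\alpha$-separated, where $\alpha\le1$, and $G:\mathbb Z^2\to\mathbb C$ is supported in a square of side $1/\alpha$, then $\sum_i|\widehat G(\theta_i)|^2\lesssim\alpha^{-2}\|G\|_2^2$.

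**Lemma 3.1.** *Suppose that $E(Z)\ge|Z|^3/K$, that $L\ge2$ is an integer, and that $\log|Z|\ge C(\log K)^6\log(KL)$. Then some arithmetic progression with $L$ distinct terms has at least $K^{-C}L$ terms in $Z$.*

*Proof.* Take $Z'$ from (T1). By (T3), $2Z'-2Z'$ contains a proper progression of some dimension $k\ge1$ and of size at least $L^k$. It therefore contains an arithmetic progression $V$ with $L$ distinct terms. By (T2), $|Z'-V|\le K^C|Z'|$. Thus some $z$ has at least $K^{-C}L$ representations $z'-v$ with $z'\in Z'$ and $v\in V$, and $z+V$ is as required. $\square$

In the rest of this section, $X$ is admissible, the numbers $Q,R,\delta\ge1$ are dyadic, $Q$ exceeds a large absolute constant, and $t=R\delta$.

Let $B$ be the part of $X$ in some $t$-cell. A slope $s\in[-Q,Q]$ is *$Q$-bad* for $B$ if
$$\Big|\sum_{b\in B}e\big(\xi\pi_s(b)\big)\Big|\ge t/Q\qquad\text{for some $\xi$ with }Q^{-1}\le\delta|\xi|\le Q.$$

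**Lemma 3.2.** *Let $\log R\ge C(\log Q)^7$. Assume either that* (a) *$X$ is $Q$-full at every scale up to $t$, or that* (b) *$\delta=1$ and $X$ is free. Then the $Q$-bad slopes for $B$ can be covered by at most $R/Q$ intervals of length $2/R$.*

*Proof.* Suppose not. Then there are more than $R/Q$ bad slopes $s_i$ that are $1/R$-separated. Let $\xi_i>0$ be corresponding frequencies, and put $\zeta_i=\xi_i(-s_i,1)$. Then $|\zeta_i|\le2Q^2/\delta$. Since $\xi_i|s_i-s_j|\le(1+Q)|\zeta_i-\zeta_j|$, the $\zeta_i$ are $(2Q^2t)^{-1}$-separated.

Put $\delta'=\delta Q^{-4}$. For $z\in\mathbb Z^2$, let $g(z)$ count the points of $B$ in the $\delta'$-cell with lower left corner $\delta'z$, and let $Z$ be the support of $g$. By (2.2), $g\le2\delta$ and $|B|\le2t$.

Moving each point to the corner of its cell alters each phase by $O(Q^{-2})$, so $|\widehat g(\delta'\zeta_i)|\ge t/(2Q)$. The points $\delta'\zeta_i$ have norm at most $2Q^{-2}$ and are $(2Q^6R)^{-1}$-separated, while $Z$ lies in a square of side $Q^4R$. Applying (T4) to $g*g$ gives
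$$\frac RQ\Big(\frac t{2Q}\Big)^4\lesssim Q^{12}R^2\delta^4E(Z),$$
so that $E(Z)\gtrsim Q^{-17}R^3$. Also $|Z|\le2Q^5R$, by fullness in case (a) and because $|B|\le 2R$ in case (b). Hence $E(Z)\ge Q^{-33}|Z|^3$ and $|Z|\ge Q^{-6}R$.

By Lemma 3.1 there is an absolute integer $C_1$ such that, with $M=Q^{C_1+6}$, some progression of $M^2$ terms has at least $Q^{-C_1}M^2$ terms in $Z$. Let $(v_1,v_2)\ne0$ be its difference. In case (b) the corresponding $\delta'$-cells lie in a strip of width less than 1, contradicting freeness.

Consider case (a). If $|v_2|\le M|v_1|$, these cells lie in a strip of height $M\delta$, and each contains at least $\delta Q^{-5}$ points. Then (2.2) gives $M\le4Q^{C_1+5}$, which is false.

If $|v_2|>M|v_1|$, choose $M$ consecutive terms of which at least $Q^{-C_1}M$ lie in $Z$. Let $w$ be dyadic with $w\le|v_2|\delta'<2w$, so that $\delta'\le w\le t$. The occupied $\delta'$-cells of these terms lie in distinct $w$-cells, all contained in a vertical strip of width $4w$. Fullness and (2.2) give
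$$Q^{-C_1}M\max\{1,w/Q\}\le8\max\{1,w\},$$
which is again false. $\square$

We come to the stability theorem. Let $u,r$ be dyadic with $R^3\delta\le u\le r$, and let $W\ge t$. Let $\mathcal G\subseteq X^3$ satisfy the following conditions.

(G1) *Every $(a,b,c)\in\mathcal G$ satisfies*
$$u/Q\le x_b-x_a\le Qu,\qquad x_c-x_b\ge r/Q,\qquad x_c-x_a\le Qr,\qquad |s_{ab}|\le Q,$$
*and all the $x_b$ lie in one interval of length $W$.*

(G2) *Whether $(a,b,c)\in\mathcal G$ depends only on $c$ and on the $t$-cells containing $a$ and $b$.*

For $w>0$, put
$$T(w)=\sum_{(a,b,c)\in\mathcal G}\phi_w\big(D(a,b,c)\big).$$

**Theorem 3.3.** *Let $\log R\ge(\log Q)^8$. Assume* (G1), (G2), *and one of the following:*

(a) *$X$ is $Q$-full at every scale up to $r$;*

(b) *$\delta=1$, $X$ is free and $Q$-full at scale $R$, and $r/u\ge R/Q$.*

*Then $|T(\delta)-T(\delta^*)|\le rW/Q$ whenever $\delta\le\delta^*\le Q\delta$.*

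*Proof.* Let $L=r/u$ and $\epsilon=Q^{-j}$, where $j$ is a large absolute integer to be chosen last. In this proof $f\lessapprox g$ means $f\le Q^Cg$, with $C$ independent of $j$. The function $\psi=\phi_\delta-\phi_{\delta^*}$ is supported in $[-Q\delta,Q\delta]$, is bounded by $1/\delta$, and has Lipschitz constant at most $2/\delta^2$. Moreover

$$(3.1)\qquad |\widehat\psi(\xi)|\lesssim\min\big\{Q\delta|\xi|,\ (1+\delta|\xi|)^{-2}\big\}.$$

We identify a $t$-cell with the part of $X$ that it contains. Fix a cell $B$ containing a middle point of a triple of $\mathcal G$, and fix $b_0\in B$. For a cell $A$, let $\Gamma$ be the set of $c$ such that $A\times B\times\{c\}$ lies in $\mathcal G$ and contains a triple with $|D|\le Q\delta$. By (G2), the pair $A,B$ contributes
$$\Sigma_A=\sum_{A\times B\times\Gamma}\psi(D)$$
to $T(\delta)-T(\delta^*)$. Suppose $\Gamma\ne\varnothing$, fix $a_0\in A$, and put $s=s_{a_0b_0}$ and $z_p=\pi_s(p-a_0)$.

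*Linearization.* On $A$ and $B$ we have $|z_p|\le2Qt$. By (2.1),
$$D=z_b-z_a-\beta(z_c-z_a),\qquad Q^{-2}\le L\beta\le Q^2 .$$
It follows that $|z_c|\lessapprox Lt$ on $\Gamma$. Put $\beta_c=(x_{b_0}-x_{a_0})/(x_c-x_{a_0})$. Then $|\beta/\beta_c-1|\lessapprox t/u$, so replacing $\beta$ by $\beta_c$ changes $D$ by $\lessapprox t^2/u\le\delta/R$. In the term $\beta_cz_a$, we further round $\beta_c$ down to a multiple of $\epsilon/R$. This gives

$$(3.2)\qquad |D-(z_b-\lambda_cz_a-w_c)|\lessapprox\epsilon\delta,$$

where $Q^{-2}\le\lambda_c\le1$ and $w_c=\beta_cz_c=(x_{b_0}-x_{a_0})(s_{a_0c}-s)$.

We claim that $\lambda_c$ takes $\lessapprox1/\epsilon$ values on $\Gamma$. In case (b) this holds because $\beta_c\le Q^3/R$. In case (a), the $Lt$-cells meeting $\Gamma$ lie in a strip of height $\lessapprox Lt$. By fullness and (2.2), there are $\lessapprox1$ of them. Within each, $\beta_c$ varies by at most $Q^3t/r\le\epsilon/R$, and the claim follows.

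By (2.2), $|A|,|B|\le2t$ and $|\Gamma|\lessapprox Lt$. An interval of length $\delta$ contains $\lessapprox\delta$ of the $z_b$, and $\lessapprox\delta$ of the $\lambda z_a$ for any fixed $\lambda\ge Q^{-2}$. It contains $\lessapprox L\delta$ of the $w_c$, since this condition confines $c$ to a strip of height $Q^2L\delta$.

In particular, $\lessapprox Lt^2\delta$ triples have $|z_b-\lambda_cz_a-w_c|\le2Q\delta$. Therefore

$$(3.3)\qquad |\Sigma_A|\lessapprox Lt^2,$$

and replacing $D$ by its approximation in (3.2) changes $\Sigma_A$ by $\lessapprox\epsilon Lt^2$.

*Fourier estimate.* Suppose that $s$ is not $\epsilon^{-4}$-bad for $B$. Fix a value $\lambda$, and let
$$F_A(\xi)=\sum_{a\in A}e(\xi\lambda z_a),\qquad F_B(\xi)=\sum_{b\in B}e(\xi z_b),\qquad F_\Gamma(\xi)=\sum_{c\in\Gamma:\,\lambda_c=\lambda}e(\xi w_c).$$
The part of the linearized sum with $\lambda_c=\lambda$ equals $\int\widehat\psi\,F_B\,\overline{F_AF_\Gamma}\,d\xi$.

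If $J$ is an interval of length $1/\delta$, majorizing $1_J$ by a multiple of a translate of $\widehat{\phi_\delta}$ gives
$$\int_J\Big|\sum_ie(\xi\theta_i)\Big|^2d\xi\lesssim\delta^{-1}\#\{(i,k):|\theta_i-\theta_k|\le\delta\}$$
for any reals $\theta_i$. Hence $\int_J|F_A|^2\lessapprox t$ and $\int_J|F_\Gamma|^2\lessapprox L^2t$, so $\int_J|F_AF_\Gamma|\lessapprox Lt$.

We have $|F_B|\le\epsilon^4t$ when $\epsilon^4\le\delta|\xi|\le\epsilon^{-4}$, and $|F_B|\le2t$ always. With (3.1), this shows that
$$|\widehat\psi F_B|\lessapprox\epsilon^2t(1+\delta|\xi|)^{-3/2}\qquad\text{for all }\xi.$$
The integral is thus $\lessapprox\epsilon^2Lt^2$. Summing over $\lambda$, we obtain

$$(3.4)\qquad |\Sigma_A|\lessapprox\epsilon Lt^2 .$$

*Summation over cells.* The relevant cells $A$ lie in a vertical strip of width $\lessapprox u$. By fullness and (2.2), they number $\lessapprox u/t$.

Apply Lemma 3.2 with $\epsilon^{-4}$ in place of $Q$. The bad slopes are covered by $\epsilon^4R$ intervals of length $2/R$. The cells $A$ whose slope $s$ belongs to one such interval lie in a strip of height $\lessapprox u/R$, so they number $\lessapprox u/(Rt)$. Thus (3.4) applies to all but $\lessapprox\epsilon^4u/t$ cells, and for those we use (3.3).

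The contribution of $B$ is therefore $\lessapprox\epsilon Ltu=\epsilon rt$. There are $\lessapprox W/t$ cells $B$, so $|T(\delta)-T(\delta^*)|\lessapprox\epsilon rW$. Now choose $j$ large. $\square$

## 4. Points on a curve

This section contains the proof of Theorem 2.3. Suppose that it fails for some large $N$, and let $\Lambda$ be the least dyadic number exceeding $\exp\{(\log N)^{1/10}\}$. We have an admissible set $X$, with $|X|\ge N/\Lambda$, on a curve of length at most $N$. Translate it so that no point lies on the boundary of a cell. Put $Q=\Lambda^{10}$, and let $R$ be the least dyadic number with $\log R\ge(\log Q)^8$.

For $t=1,2,4,\dots$ up to $N$ in turn, delete the contents of each $t$-cell with fewer than $t/\Lambda^2$ remaining points. The curve meets $O(N/t)$ cells of side $t$, so we lose $O(N\Lambda^{-2}\log N)$ points altogether. A later deletion either empties a smaller cell or leaves it untouched. We may thus assume that $|X|\ge N/(2\Lambda)$ and that $X$ is $Q$-full at every scale up to $N$.

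We next choose a tolerance. Let
$$I(w)=\sum_{a,b\in X}\frac1{\max\{w,|a-b|\}} .$$
This is non-increasing in $w$. Since the abscissae are 1-separated,
$$N/(4\Lambda^2)\le I(w)\lesssim N\log N\qquad\text{for }1\le w\le N.$$
Fix a small absolute constant $\epsilon_0>0$. There is an integer $0\le k\lesssim\log\Lambda$ such that $\delta=R^{6k}$ satisfies $I(R^6\delta)\ge(1-\epsilon_0)I(\delta)$. All the scales used here are less than $N$, because $(\log\Lambda)^9=o(\log N)$.

Write $I=I(\delta)$. Call an ordered pair $(a,b)$ *near* if $|a-b|\le R^5\delta$, allowing $a=b$, and *far* otherwise. A near pair loses at least half its weight in passing from $I(\delta)$ to $I(R^6\delta)$. Near pairs therefore contribute at most $2\epsilon_0I$ to $I$.

Let $M=\Lambda^3$. Pairs with $|s_{ab}|>M$ contribute $\lesssim M^{-1}N\log N=o(I)$. So far pairs with $|s_{ab}|\le M$ contribute at least $I/2$.

Give the set of lines its usual motion-invariant measure. The lines passing within distance $\delta$ of both $a$ and $b$ have measure

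$$(4.1)\qquad \int_0^\pi\big(2\delta-|a-b||\cos\theta|\big)_+\,d\theta\asymp\frac{\delta^2}{\max\{\delta,|a-b|\}} .$$

For a far pair with $|s_{ab}|\le M$, all these lines have slope in $[-2M,2M]$. We integrate only over lines with such slopes. Let $m(\ell)$ count the points of $X$ within distance $\delta$ of $\ell$, and let $\nu(\ell)$ count the near pairs among them. By (4.1),
$$\int m\lesssim\delta N,\qquad\int m^2\gtrsim\delta^2I,\qquad\int\nu\lesssim\epsilon_0\delta^2I,$$
with constants independent of $\epsilon_0$. If $\epsilon_0$ is small, the set $\mathcal L$ of lines with $\nu\le m^2/6$ carries at least half of $\int m^2$. By the Cauchy–Schwarz inequality,
$$\int_{\mathcal L}m^3\gtrsim\frac{(\delta^2I)^2}{\delta N}\gtrsim\delta^3N\Lambda^{-4}.$$

For $\ell\in\mathcal L$, at least $m^3-3\nu m\ge m^3/2$ of the ordered triples within distance $\delta$ of $\ell$ are pairwise far. Label such a triple $a,b,c$ from left to right. Its points are within vertical distance $3M\delta$ of $\ell$, so

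$$(4.2)\qquad |D(a,b,c)|\le6M\delta,\qquad|s_{ab}|\le3M,\qquad \min\{x_b-x_a,\,x_c-x_b\}\ge R^4\delta .$$

By (4.1), the triple is counted by a set of lines of measure $\lesssim\delta^2/(x_c-x_a)$. Hence the sum of $1/(x_c-x_a)$ over triples satisfying (4.2) is $\gtrsim\delta N\Lambda^{-4}$.

After reflecting in the vertical axis if necessary, half of this sum comes from triples with $x_b-x_a\le x_c-x_b$. There are then dyadic $u,r$ with $R^4\delta\le u\le r\le N$ such that at least $r\delta N\Lambda^{-5}$ triples satisfy (4.2) and
$$u\le x_b-x_a<2u,\qquad r\le x_c-x_b<2r .$$

Put $\delta_0=16M\delta$. Let $\mathcal G$ consist of all triples obtained from these by replacing $a$ and $b$ by points of $X$ in the same $R\delta_0$-cells. Then
$$T(\delta_0)\ge\frac{r\delta N\Lambda^{-5}}{2\delta_0}\ge rN\Lambda^{-9}.$$
We have $u\ge R^3\delta_0$. Condition (G1) holds with $W=N$, and (G2) holds for all cell sides up to $R\delta_0$. Theorem 3.3(a) therefore gives $|T(w)-T(2w)|\le rN/Q$ for $w=1,2,4,\dots,\delta_0/2$. Consequently
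$$T(1)\ge rN\big(\Lambda^{-9}-\Lambda^{-10}\log_2N\big)>0 .$$
But $T(1)=0$, since $X$ is admissible. This proves Theorem 2.3. $\square$

## 5. Proofs of Theorem 2.1 and Corollary 2.2

Let $P\subseteq[0,N]^2$ be free, with $N$ large. Put
$$\Lambda_i=\exp\{(\log N)^{11^{\,i-7}}\},\qquad0\le i\le6,$$
so that $\log\Lambda_{i+1}=(\log\Lambda_i)^{11}$. Let $Q$ and $S$ be the least dyadic numbers exceeding $\Lambda_5^2$ and $\Lambda_6$ respectively. We assume that $|P|\ge N\Lambda_0^{-1/2}$ and derive a contradiction. This suffices for Theorem 2.1(a), since $11^{-7}>10^{-8}$.

**Lemma 5.1.** *At most $N/S$ points of $P$ have another point of $P$ within distance $S$.*

*Proof.* For each such point $a$, choose such a neighbour $b(a)$. Divide these points into at most $13S$ classes, in each of which the directions of the lines through $a$ and $b(a)$ lie in an arc of length $1/(4S)$. Fix a class, and rotate so that its arc contains the vertical. Let $Y$ be an admissible subset containing at least half the class.

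We claim that $|x_a-x_c|\ge|a-c|/(2S)$ for distinct $a,c\in Y$. This is clear if $|a-c|\le S$. Otherwise $c\ne b(a)$, and by freeness $b(a)$ is at distance greater than 1 from the line $ac$. The sine of the angle between $c-a$ and $b(a)-a$ therefore exceeds $1/S$, which gives the claim.

Joining the points of $Y$ from left to right now produces a curve of length at most $3SN$. By Theorem 2.3, the classes together have at most $78S^2N\exp\{-(\log N)^{1/10}\}\le N/S$ points. $\square$

Remove these points, and pass to an admissible subset containing at least half of the rest. Let $N_1\in(N,2N]$ be dyadic. For $t=S,2S,\dots,N_1$ in turn, take away the contents of every $t$-cell that still has at least $t/Q$ points, and call the points so taken $X_t$.

Fewer than $2N/Q$ points are left at the end. Hence $|X_R|\ge N/\Lambda_0$ for some dyadic $R\in[S,2N]$. We fix this $R$ and put $X=X_R$.

The set $X$ is free, admissible, $S$-separated, and $Q$-full at scale $R$. For $S\le t<R$, every $t$-cell contains fewer than $t/Q$ of its points. Therefore

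$$(5.1)\qquad \#\{q\in X:0<|p-q|\le w\}\lesssim w/Q\qquad\text{for }p\in X,\ 0<w<R .$$

From now on, squares have sides parallel to the axes. The following lemma is proved in Section 6.

**Lemma 5.2.** *Let $0\le i\le4$. Suppose that a square of side $W\le N$ contains at least $\max\{2,W/\Lambda_i\}$ points of $X$. Then some square of side*
$$W'\le\min\{R^{3.1},\,WR^{-0.9}\}$$
*contains at least $\max\{2,W'/\Lambda_{i+1}\}$ points of $X$.*

*Proof of Theorem 2.1.* Apply Lemma 5.2 five times, starting with $W=N$. We reach a square of side at most $R^{3.1-3.6}<1$ containing two points of $X$. This is impossible, since $X$ is admissible. $\square$

*Proof of Corollary 2.2.* We may assume $d\ge3$. Choose a flat $F$ of dimension $d-3$ through $d-2$ of the points. Project orthogonally along $F$ onto $\mathbb R^3$, sending $F$ to the origin. If a further point lies in $F$, then $d+1$ points lie in a hyperplane.

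Otherwise, project the images of the other points radially onto the boundary of $[-1,1]^3$. One face receives at least $n/7$ of them, counted with multiplicity. By Theorem 2.1(b), three of these lie within distance $w\lesssim n^{-1}\exp\{-(\log n)^\gamma\}$ of a line in that face. The plane through this line and the origin pulls back to a hyperplane that contains $F$ and passes within $\sqrt d\,w$ of the three original points. $\square$

## 6. Proof of Lemma 5.2

Write $\Lambda=\Lambda_i$ and $K=\Lambda_{i+1}^{1/2}$. In this section $f\lessapprox g$ means $f\le\Lambda^Cg$; in particular $\log N\lessapprox1$. Note that $K$ exceeds every fixed power of $\Lambda$, that $Q\ge K^4$, and that $S$ exceeds every fixed power of $Q$.

Let the given square contain $n$ points of $X$. Then $W\ge S/2$ and $W/\Lambda\le n\le2W$. Let $Y_-$ and $Y_+$ be the leftmost and the rightmost $\lfloor n/3\rfloor$ of these points. For $a\in Y_-$ and $c\in Y_+$ we have $x_c-x_a\ge n/3$ and $|s_{ac}|\le3\Lambda$.

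**Step 1: finding the smaller square.** Fix $c\in Y_+$. Cut $[-3\Lambda,3\Lambda]$ into at most $7\Lambda W/K$ intervals of length at most $K/W$, and group the points $a\in Y_-$ by the interval containing $s_{ac}$. Every point in the group of $a$ is within vertical distance $K$ of $\ell_{ac}$.

Put $u_0=200\Lambda^2W/K$. In each group, all but at most $2W/u_0$ points have another member of the group to their right, within horizontal distance $u_0$. The exceptions number at most $0.07n$ in total.

Let $b=b(a,c)$ be the first point of $Y_-$ to the right of $a$ that is within vertical distance $K$ of $\ell_{ac}$. We have shown that $b$ exists and satisfies $x_b-x_a\le u_0$ for $\gtrsim n^2$ pairs $(a,c)$. So there is a dyadic $u\le u_0$ for which $\gtrapprox W^2$ of these triples satisfy $u\le x_b-x_a<2u$. For them,

$$(6.1)\qquad |D(a,b,c)|\le K,\qquad|s_{ab}-s_{ac}|\le K/u .$$

Since $|a-b|\ge S$, we have $u\ge K$, and hence $|s_{ab}|\le4\Lambda$.

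Now cut $[-3\Lambda,3\Lambda]$ into at most $7\Lambda u/K$ intervals of length at most $K/u$. Discard $(a,b,c)$ if the interval containing $s_{ac}$ contains $s_{ac'}$ for fewer than $\Lambda^{-C}KW/u$ points $c'\in Y_+$. For large $C$, at most half the triples are discarded.

Let $\mathcal T$ be the set of remaining triples, and $\mathcal E$ the set of their pairs $(a,b)$. By (6.1) and (2.2), a pair belongs to at most $8KW/u$ triples. Thus

$$(6.4)\qquad |\mathcal T|\gtrapprox W^2,\qquad|\mathcal E|\gtrapprox Wu/K .$$

Every $(a,b)\in\mathcal E$ has two properties.

(P1) *There are $\gtrapprox KW/u$ points of $Y_+$ within vertical distance $2KW/u$ of $\ell_{ab}$.*

(P2) *No $p\in Y_-$ with $0<x_p-x_a<u/2$ is within vertical distance $K/2$ of $\ell_{ab}$.*

The first follows from (6.1) and the discarding rule. For the second, such a $p$ would by (6.1) be within vertical distance $K$ of $\ell_{ac}$, contrary to the choice of $b$.

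By (6.4), some $a$ is the first point of $\gtrapprox u/K$ pairs. It follows that a square of side $W'=16\Lambda u$ contains at least $\max\{2,W'/K^2\}$ points of $X$. Since $K^2=\Lambda_{i+1}$, it remains only to prove that $u\le WQ^3/R$ and $u<R^3$.

**Step 2: proof that $u\le WQ^3/R$.** Suppose otherwise, and put
$$h=\frac n{100u},\qquad H=\frac{8KW}u .$$
Then $K\lessapprox h\le W/(50u)$, $H/h\lessapprox K$, and $H\le R/Q^2$.

Give the affine functions $\ell(x)=sx+v$ the measure $ds\,dv$. Let $\|\ell\|$ be the supremum of $|\ell|$ over the horizontal projection of the given square. A ball of radius $h$ in this norm has measure $4h^2/W$, and the slopes of its members are within $1/(25u)$ of the slope of its centre. Let $U$ be the union of the balls of radius $h$ about the $\ell_{ab}$ with $(a,b)\in\mathcal E$. Define
$$f_w(\ell)=\sum_{c\in Y_+}\phi_w\big(y_c-\ell(x_c)\big).$$

For $(a,b)\in\mathcal E$ and $c\in Y_+$, admissibility gives
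$$|y_c-\ell_{ab}(x_c)|=|D(a,b,c)|\,\frac{x_c-x_a}{x_b-x_a}>\frac n{6u}>2h .$$
So $f_h=0$ on $U$, whereas $f_H\gtrapprox1$ on $U$ by (P1). With $\sigma=5\Lambda$ and $\Psi=(\phi_H-\phi_h)*(\phi_H-\phi_h)$, we obtain
$$|U|\lessapprox\int_{-\sigma}^\sigma\int_{\mathbb R}(f_H-f_h)^2\,dv\,ds=\sum_{c,c'\in Y_+}\int_{-\sigma}^\sigma\Psi\big(\pi_s(c-c')\big)\,ds .$$
The function $\Psi$ has integral zero, is supported in $[-2H,2H]$, and satisfies $\|\Psi\|_\infty\le2/h$ and $\|\Psi\|_1\le4$. Each diagonal term is therefore $\lessapprox1/h$.

A term with $c'\ne c$ vanishes unless one of $\pi_{\pm\sigma}(c-c')$ lies in $[-2H,2H]$. For given $c$, this leaves $O(H)$ points $c'$, by (2.2). For these, $|c-c'|\lessapprox|x_c-x_{c'}|+H$, and the term has absolute value at most
$$\min\Big\{\frac{4\sigma}h,\ \frac4{|x_c-x_{c'}|}\Big\}\lessapprox\frac K{|c-c'|}.$$
By (5.1), the sum of $1/|c-c'|$ over these $c'$ is $\lesssim Q^{-1}\log N+H/R\lessapprox1/Q$. Hence
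$$|U|\lessapprox W(h^{-1}+K^{-3}).$$

Let $m$ be the largest number of our balls with a common member $\ell$. By (6.4),
$$|U|\ge\frac{4h^2|\mathcal E|}{Wm}\gtrapprox\frac{Wh}{Km},$$
and so

$$(6.5)\qquad \frac h{Km}\lessapprox\frac1h+\frac1{K^3}.$$

The $m$ pairs in question have distinct first points. Indeed, two pairs $(a,b)$ and $(a,b')$ would have slopes within $2/(25u)$ of each other, giving a triple with $|D|<1$. The first points lie within vertical distance $h$ of $\ell$, so $m\le8h$ by (2.2). Then (6.5) yields $h\lessapprox K$. Since also $K\lessapprox h$, a second use of (6.5) yields $m\gtrapprox K$.

We now show that many of these first points lie on a short curve, after an affine change of coordinates. Put $h'=\min\{h,K/4\}$. The ball of radius $h$ about $\ell$ is covered by $\lessapprox1$ balls of radius $h'$. Thus, for some $\ell'$, there are $\gtrapprox K$ of the $m$ pairs with $\|\ell_{ab}-\ell'\|\le h'$. By (P2), the abscissae of their first points are $u/2$-separated. Keeping every fourth one, we obtain a set $Z$ of $\gtrapprox K$ points whose abscissae are $2u$-separated.

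Let $a,a'\in Z$ with $x_a<x_{a'}$, and let $b$ be the partner of $a$. Then $x_a<x_b<x_{a'}$, and admissibility gives $|s_{ab}-s_{aa'}|>1/(2u)$. So $s_{aa'}$ differs from the slope of $\ell'$ by at least $1/(4u)$.

The map
$$(x,y)\mapsto\big(x/(2u),\ y-\ell'(x)\big)$$
preserves $D$, and therefore takes $Z$ to an admissible set. The ordinates of this set lie in $[-h',h']$, and all its chords have slope at least $\frac12$ in absolute value. Joining its points from bottom to top gives a curve of length at most $2\sqrt5\,h'\le2K$. By Theorem 2.3,
$$K\lessapprox|Z|\le2K\exp\{-(\log K)^{1/10}\}.$$
This is false, because $\log K=\frac12(\log\Lambda)^{11}$.

**Step 3: proof that $u<R^3$.** Suppose that $u\ge R^3$, and let $r\in[W,2W)$ be dyadic. Let $\mathcal G$ be obtained from $\mathcal T$ by allowing $a$ and $b$ to be replaced by any points of $X$ in the same $R$-cells.

We apply Theorem 3.3(b) with $\delta=1$ and $\delta^*=2K$, and with $Q^4$ and $3W$ in place of $Q$ and $W$. Condition (G2) holds by construction. Condition (G1) holds because $R\le u^{1/3}\le W^{1/3}$, while $x_c-x_b\ge n/3$ and $|s_{ab}|\le4\Lambda$ on $\mathcal T$. Step 2 gives $r/u\ge R/Q^3$, and we have $\log R\ge\log S\ge(\log Q^4)^8$.

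Since $T(1)=0$, the theorem gives $T(2K)\le6W^2/Q^4$. On the other hand, (6.1) and (6.4) give
$$T(2K)\ge\frac{|\mathcal T|}{4K}\gtrapprox\frac{W^2}K .$$
This contradiction completes the proof. $\square$
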